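\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\Real}{\mathrm{Re}\,}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\qed}{\ \ \rule{1ex}{1ex}\medskip}
\newcommand{\pf}{\noindent{\bf Proof}: }
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\begin{document}

\begin{center}{\bf\Large The Riemann hypothesis and the prime geodesic theorem\\[2pt] for almost every negatively curved surface}\\
\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\setcounter{section}{-1}
\begin{abstract}
We count closed geodesics on a compact surface of variable negative curvature whose geodesic flow has entropy $h$. For generic metrics it is expected that the Ruelle zeta function has only finitely many zeros and poles in each half plane $\Real s\geq h/2+\epsilon$, and that the prime geodesic theorem has a square-root error term. We prove both statements for almost every $C^\infty$ metric of negative curvature in every conformal class. The error term is $O(e^{(h/2+\epsilon)T})$, and the exponent $h/2$ is almost surely best possible.
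\end{abstract}

\tableofcontents

\section{Introduction}

Our subject is the distribution of the lengths of closed geodesics on a closed oriented surface $M$ of genus at least two, with a smooth metric of negative curvature. We show that exponential sums over these lengths have square-root cancellation for almost all metrics. From this we obtain a zero-free region for the zeta function, and the exact exponent of the error in the prime geodesic theorem.

We begin by recalling the problem. Let ${\cal P}$ be the set of oriented primitive closed geodesics, let $\ell_c$ be the length of $c$, and let $h$ be the topological entropy of the geodesic flow. Put
$$\pi(T)=\#\{c\in{\cal P}:\ell_c\leq T\},\qquad \zeta(s)=\prod_{c\in{\cal P}}(1-e^{-s\ell_c})^{-1},\qquad s=\sigma+it .$$
The product converges for $\sigma>h$ and continues meromorphically to the plane [G.L.P][D.Z]. If the numbers $e^{-it\ell_c}$ behaved like independent random phases, the relevant abscissa would be that of $\sum e^{-2\sigma\ell_c}$, namely $h/2$. This suggests two conjectures for generic metrics:
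\medskip

$\bullet$ (Riemann hypothesis) For each $\epsilon>0$, $\zeta$ has finitely many zeros and poles with $\sigma\geq h/2+\epsilon$.

$\bullet$ (Square-root error) Up to the contribution of these points, $\pi(T)$ is $O(e^{(h/2+\epsilon)T})$.
\medskip

\noindent The prediction that the generic gap is governed by the squared weights goes back to Dolgopyat and Pollicott [D.P]. It is formulated for expanding maps by Faure and Weich [F.W], and it is the counterpart of the $\delta/2$ conjecture of Jakobson and Naud [J.N].

In curvature $-1$ we have $h=1$, and the first statement follows from Selberg's trace formula. Even there the classical error term is $O(e^{3T/4})$ (see [He]), and to our knowledge the second statement is not known for any compact surface. In variable curvature Margulis [Mar] proved $\pi(T)\sim e^{hT}/hT$. Pollicott and Sharp [P.S], using the estimates of Dolgopyat [D], obtained a zero-free strip and an error $O(e^{h'T})$ with an unspecified $h'<h$.

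Faure and Tsujii proved a Riemann hypothesis for a differently weighted zeta function [F.T.2]. For $\zeta$ itself their band estimates [F.T.1] lead to the abscissa $\lambda/2$, where $\lambda$ is the maximal expansion rate of the flow. By Ruelle's inequality and Katok's theorem [K], $\lambda>h$ unless the curvature is constant. The closest generic result we know concerns a model, the suspension semiflows of angle multiplying maps. For generic roof functions Tsujii [T] obtains there an explicit error exponent, which is at least $3h/4$.

We now specify the random metrics. Fix a hyperbolic metric $g_0$ on $M$, which is used to measure distances on $M$ and $C^m$ norms. Let $q_0$ be so large that $2^{1-q_0}$ is less than its injectivity radius. For $q\geq q_0$ choose a maximal $2^{-q-1}$-separated set $\{x_{q,j}\}_j$ in $M$, and put
$$\psi_{q,j}(x)=\psi\big(2^q\,{\rm dist}(x,x_{q,j})\big).$$
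Here $\psi$ is smooth, $0\leq\psi\leq1$, $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. Let the $\omega_{q,j}$ be independent random variables with a common density in $C_0^\infty(-1,1)$. Given any smooth metric $g$, set
$$W_q=2^{-q^2}\sum_j\omega_{q,j}\psi_{q,j},\qquad W=\sum_{q\geq q_0}W_q,\qquad g_\omega=e^{2W}g .$$
Since $\|W_q\|_{C^m}\leq C_m2^{mq-q^2}$, each $g_\omega$ is $C^\infty$. If $g$ has negative curvature and $q_0$ is large, then so does every $g_\omega$. Below, $h$, $\zeta$ and $\pi$ refer to $g_\omega$.
\medskip

\noindent{\bf Theorem A}~~~{\it For almost every $\omega$ such that $g_\omega$ has negative curvature, and for every $\epsilon>0$, the function $\zeta$ has only finitely many zeros and poles in $\sigma\geq h/2+\epsilon$. In this half plane $\log\zeta(s)=O(|t|^\epsilon)$ for large $|t|$.}
\medskip

For the counting function we write $\Li_s(T)=\int_1^Te^{sy}\,dy/y$.
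\medskip

\noindent{\bf Theorem B (a)}~~~{\it For almost every $\omega$ such that $g_\omega$ has negative curvature, and for every small $\epsilon>0$,
$$\pi(T)=\Li_h(T)+\sum_{j}\nu_j\Li_{s_j}(T)+O(e^{(h/2+\epsilon)T}).$$
The sum is over the finitely many zeros and poles $s_j$ of $\zeta$ with $h/2+\epsilon\leq\Real s_j<h$, and $-\nu_j$ is the order of $\zeta$ at $s_j$.}
\medskip

In constant curvature the secondary terms are those produced by the small eigenvalues of the Laplacian. The next result shows that the exponent is exact.
\medskip

\noindent{\bf Theorem B (b)}~~~{\it For almost every $\omega$ such that $g_\omega$ has negative curvature, there is no finite linear combination of the functions $\Li_s$ which approximates $\pi(T)$ to within $O(e^{\sigma T})$ with $\sigma<h/2$.}
\medskip

The law of $W$ does not depend on $g$, so the results can be stated without reference to it. A Borel subset of $C^\infty(M)$ is {\it shy} [H.S.Y] if all its translates are null for one compactly supported probability measure.
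\medskip

\noindent{\bf Corollary}~~~{\it The functions $u\in C^\infty(M)$ for which $e^{2u}g_0$ has negative curvature and violates one of the three conclusions lie in a shy set. In particular the conclusions hold for a $C^\infty$-dense set of negatively curved metrics in every conformal class.}
\medskip

The method comes from Zelditch's work on level spacings of integrable quantum maps [Z]. He expands a mean square over a family of phases. A parameter which enters linearly removes every term that fails an exact relation, the remaining terms are counted, and summability gives convergence almost everywhere. Here the $\omega_{q,j}$ take the place of the linear parameter. The relation they impose is that two tuples of geodesics draw nearly the same picture on $M$. Very few tuples draw a given picture, so we can bound all moments, for lengths up to any multiple of $\log|t|$. This is long enough for a transfer operator to carry the cancellation to all lengths.

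Several other ingredients have precedents. Localized changes of the metric were used to separate lengths by Schenck [Sc], and traces with random roof functions were studied by Gossart [Go]. Our count of pictures resembles the count of walks in the work of Mohanty, O'Donnell and Paredes on signed graphs [M.O.P]. The roof function of \S1.2 is modelled on Lalley's [L], and Lemma \ref{ruelle} is Ruelle's telescoping argument [R][P.S].

The proof says nothing about any prescribed metric, or about real analytic metrics. We also do not prove that zeros or poles accumulate at the line $\sigma=h/2$. It would be interesting to treat higher dimensions, where Lemma \ref{jacobi}(ii) is no longer available.

\section{Coding of geodesics}

In this section the metric is fixed, with curvature $K\leq-\kappa^2<0$, and constants may depend on it. Let $\Gamma=\pi_1(M)$ act on the universal cover $\tilde M$, with distance $d$ and base point $o$. We use three known facts:
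\begin{itemize}
\item $\sum_{\gamma\in\Gamma}e^{-\sigma d(o,\gamma o)}<\infty$ for $\sigma>h$ [Man];
\item $\pi(T)\sim e^{hT}/hT$ [Mar];
\item $\zeta$ is meromorphic in the plane [G.L.P], and is holomorphic and nonzero on $\sigma\geq h$ apart from a simple pole at $h$ [P.P].
\end{itemize}

\subsection{The Bowen--Series coding}

We quote the following from [B.S][Se]; see also [Po]. It does not involve the metric.

\begin{theo}\label{BS} One can realize $\Gamma$ as a Fuchsian group, partition the circle at infinity into finitely many arcs $I_a$, and choose $\gamma_a\in\Gamma$, as follows. The map equal to $\gamma_a^{-1}$ on $I_a$ is Markov, and some iterate of it is uniformly expanding. With finitely many exceptions on each side, $a_1\dots a_n\mapsto\gamma_{a_1}\cdots\gamma_{a_n}$ is a bijection from the primitive periodic orbits of the associated subshift to the primitive conjugacy classes of $\Gamma$.
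\end{theo}

All words below are admissible for this subshift. For $w=a_1\dots a_n$ put $|w|=n$, $\gamma_w=\gamma_{a_1}\cdots\gamma_{a_n}$ and $\ell(w)=d(o,\gamma_wo)$. The empty word has $\ell=0$.

If $a$ can follow $w$, then $\gamma_w$ maps $I_a$ onto the cylinder arc of $wa$, with exponentially small derivative. Hence $\gamma_w\neq1$ for $n\geq1$. Words of the same length and with the same last letter give distinct elements. Also $\gamma_w$ displaces the centre of the hyperbolic disc by at least $n/C-C$, so that
$$n/C-C\leq\ell(w)\leq Cn .$$
The same holds for subwords, so the prefixes of a word trace out a uniform quasi-geodesic. By the Morse lemma $\gamma_vo$ is within bounded distance of the segment $[o,\gamma_{vw}o]$, and
\begin{equation}\label{add}\ell(vw)=\ell(v)+\ell(w)+O(1).\end{equation}
For every $\sigma_0>h/2$, the convergence of the Poincar\'e series now gives $\beta>0$ such that
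\begin{equation}\label{beta}\sum_{|w|=n}e^{-2\sigma\ell(w)}\leq Ce^{-4\beta n}\qquad(\sigma\geq\sigma_0).\end{equation}

Call $w$ {\it cyclic} if $ww$ is admissible, and let $c(w)$ be the conjugacy class of $\gamma_w$. Put
$$Z_n(s)=\sum_{|w|=n,\ w\ {\rm cyclic}}e^{-s\ell_{c(w)}} .$$
By Theorem \ref{BS}, each class occurs at most $Cn$ times in this sum, and for $\sigma>h$
\begin{equation}\label{euler}\log\zeta(s)=\sum_{n\geq1}\frac{Z_n(s)}n+\sum_{\rm finite}\pm\log(1-e^{-s\ell_c}).\end{equation}
The finite sum is holomorphic for $\sigma>0$ and bounded for $\sigma\geq h/2$.

\subsection{The roof function}

For $x,y\in\tilde M$ at distance $L$, let $Y$ solve $Y''+KY=0$ along the segment from $x$ to $y$, with $Y(0)=0$ and $Y'(0)=1$. Put $J(x,y)=Y(L)$, which is symmetric in $x$ and $y$, and
$$D(w)=\min\big(1,J(o,\gamma_wo)^{-1}\big).$$

\begin{lem}\label{jacobi} There is $\theta<1$ such that:

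(i) $D(vw)\asymp D(v)D(w)$ and $D(w)\leq C\theta^{|w|}$;

(ii) $\sum_{|w|=n}D(w)^2\leq C$;

(iii) $|\ell(apa')-\ell(ap)-\ell(pa')+\ell(p)|\leq CD(p)$ for letters $a,a'$.
\end{lem}

\pf Let $\tilde Y$ be the solution with $\tilde Y(L)=0$ and $\tilde Y'(L)=-1$. The Wronskian gives
$$J=Y\tilde Y\,(Y'/Y-\tilde Y'/\tilde Y).$$
By Riccati comparison, $Y'/Y$ and $-\tilde Y'/\tilde Y$ are at least $\kappa$, and are bounded away from the endpoints. So $J\geq2\kappa Y\tilde Y$ on the whole segment. Moreover $J(x,y)\asymp J(x,z)J(z,y)$ for $z$ on the segment at distance at least 1 from both ends.

Move $y$ at unit speed normally to the segment. The point with parameter $u$ moves at speed $Y(u)/Y(L)\leq e^{-\kappa(L-u)}$, so $\dot K(u)=O(e^{-\kappa(L-u)})$ and
$$\dot J=-\int_0^L\dot K\,Y\tilde Y\,du=O(J).$$
Motion along the segment changes $\log J$ at the rate $Y'/Y$. Hence $\log\max(1,J)$ is Lipschitz in each variable. Together with the Morse lemma and $J\geq\sinh(\kappa L)/\kappa$, this proves (i).

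By the Lipschitz property, the sum in (ii) is at most a constant times $\int_{\tilde M}\min(1,J(o,y)^{-2})\,dy$. In polar coordinates $dy=J\,dL\,d\varphi$, so the integral is finite.

The mixed derivative $\nabla_x\nabla_yd$ has norm $1/J(x,y)$. Integrating it over $[o,\gamma_a^{-1}o]\times[\gamma_po,\gamma_{pa'}o]$ gives (iii) when $p$ is long. For the finitely many short words (iii) is trivial. \qed

For an infinite word $x=x_1x_2\dots$, Lemma \ref{jacobi} shows that
$$r(x)=\lim_{N\to\infty}\big(\ell(x_1\dots x_N)-\ell(x_2\dots x_N)\big)$$
exists, and that the $N$th term differs from the limit by $O(D(x_1\dots x_N))$. Let $r_n$ be the $n$th Birkhoff sum of $r$, and let $[p]$ be the set of infinite words beginning with $p$. Summing geometric series, we find for $|w|=n$ and $x,y\in[p]$ that
\begin{equation}\label{roof}|r(x)-r(y)|\leq CD(p),\qquad r_n(wx)=\ell(wp)-\ell(p)+O(D(p)).\end{equation}
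In particular $r_n(wx)=\ell(w)+O(1)$. If $w$ is cyclic, then
$$r_n(www\dots)=\lim_{N\to\infty}\ell(w^N)/N=\ell_{c(w)} .$$

\section{Lengths under a random change of metric}

It suffices to prove the theorems when all the $g_\omega$, with $|\omega_{q,j}|\leq1$, have curvature at most $-\kappa^2<0$. Indeed, suppose that one $g_\omega$ is negatively curved. Then for some $Q$ the curvature stays below $-1/Q$ under all changes of the variables with $q\geq Q$. We condition on the variables with $q<Q$, absorb them into $g$, and take a union over $Q$.

From now on the $g_\omega$ thus form a family ${\cal G}$, bounded in $C^\infty$ and with $K\leq-\kappa^2$. The constants in this section are uniform over ${\cal G}$.

By a {\it class} we mean a nontrivial homotopy class of loops, either free or based at the image of $o$. For each metric in ${\cal G}$, a class $c$ contains a unique closed geodesic or geodesic loop, of length $\ell_c$. For the based class $\gamma_w$ this length is $\ell(w)$.

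\subsection{Variation of lengths}

\begin{lem}\label{vary} Let $g'\in{\cal G}$ and $\phi_1,\dots,\phi_m\in C^\infty(M)$. For the metrics $\exp(2\sum z_i\phi_i)g'$, the length $\ell_c$ is smooth in $z$ near $0$, and at $z=0$
$$\partial_{z_1}\ell_c=\int_c\phi_1\,ds,\qquad|\partial_{z_1}\cdots\partial_{z_m}\ell_c|\leq C_m\,\ell_c\prod_i\|\phi_i\|_{C^{m+2}} .$$
As $z_1$ varies, the geodesic moves with normal speed at most $C\|\phi_1\|_{C^1}$. The constants do not depend on $c$.
\end{lem}

\pf By scaling we may assume $\|\phi_i\|_{C^{m+2}}=1$. Take Fermi coordinates $(x,y)$, $0\leq x\leq\ell_c$, along a lift of the $g'$-geodesic. The metric $g'$ is $G^2dx^2+dy^2$, with $G=1-\frac12K(x)y^2+O(y^3)$. On $|y|\leq1$ all derivatives of $G$ are bounded independently of $c$. The graph of a function $y(x)$ has length
$$\int_0^{\ell_c}e^{\sum z_i\phi_i}\,(G^2+y'^2)^{1/2}\,dx .$$
The Euler--Lagrange equation has the form $y''=F(x,y,y',z)$, and its linearization at $y=0$, $z=0$ is
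$$y''+Ky=\sum z_i\,\partial_y\phi_i(x,0).$$
We impose Dirichlet conditions for a based class and periodic conditions for a free class.

The maximum principle gives $\|y\|_\infty\leq\kappa^{-2}\|y''+Ky\|_\infty$. So the linearized operator is an isomorphism from $C^2$ to $C^0$, with inverse bounded independently of $c$. The implicit function theorem gives a solution $y_z$, smooth in $z$, and its graph is the geodesic in the class. The linearized equation gives the bound on the speed.

Differentiate the equation repeatedly at $z=0$. By induction, the derivatives of $y_z$ in $z$ of order at most $m$ are bounded in $C^2$. Differentiating the length integral then gives the stated estimate. The formula for the first derivative holds because a geodesic is a critical point of length. \qed

\subsection{Related tuples of geodesics}

Fix $A\geq1$ and an integer $k\geq1$, and let $\tau$ be large. Constants and $o(1)$ terms may depend on $A$ and $k$. We consider only classes of $g_0$-length at most $A\log\tau$; there are at most $\tau^C$ of them. Put
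$$q=\Big\lfloor\tfrac12\sqrt{\log_2\tau}\Big\rfloor,\qquad\delta=2^{-q},\qquad\mbox{so that}\qquad\delta=\tau^{-o(1)},\quad2^{-q^2}=\tau^{-1/4+o(1)} .$$

Freeze the variables of all levels other than $q$. We write $\Ee_q$ for the expectation in the variables $\omega_j=\omega_{q,j}$, which range over a cube, and $\partial_j=\partial/\partial\omega_j$. Let $g_*$ be the metric at the centre of the cube, and let $\ell^*_c$ be its lengths. By Lemma \ref{vary} the following hold on the whole cube:
\begin{equation}\label{derivs}\ell_c=\ell_c^*+o(1),\qquad|\partial_j^m\ell_c|\leq C_m\log\tau,\qquad|\partial_j\ell_c-\partial_j\ell_c(0)|\leq\tau^{-1/2+o(1)} .\end{equation}
For the last bound, take $\phi_1=2^{-q^2}\psi_{q,j}$ and $\phi_2=W_q$, and integrate along a ray from the centre. In the same way, each geodesic stays within Hausdorff distance $C\|W_q\|_{C^1}\leq\delta/4$ of its position for $g_*$.

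For a $k$-tuple of classes $\bc$, let $|\bc|\subset M$ be the union of its $g_*$-geodesics. We call two tuples {\it related}, and write $\bc\sim\bc'$, if $|\bc|$ and $|\bc'|$ are within Hausdorff distance $10\delta$. The relation is symmetric and does not depend on the $\omega_j$.

\begin{lem}\label{separate} Suppose $\bc\not\sim\bc'$. After interchanging the tuples if necessary, there is $j$ such that the following holds on the whole cube. We have $\partial_j\ell_c=0$ for all $c$ in $\bc'$, $\partial_j\ell_c\geq0$ for all $c$ in $\bc$, and $\partial_j\ell_c\geq\tau^{-1/3}$ for some $c$ in $\bc$.
\end{lem}

\pf We may assume that some $x\in|\bc|$ is at distance more than $10\delta$ from $|\bc'|$. Choose $x_{q,j}$ within $\delta/2$ of $x$. For all parameters in the cube, the geodesics of $\bc'$ miss the support of $\psi_{q,j}$, and one geodesic of $\bc$ passes within $3\delta/4$ of $x_{q,j}$. That geodesic is not contractible, so it has an arc of length at least $\delta/C$ on which $\psi_{q,j}=1$. Now use
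$$\partial_j\ell_c=2^{-q^2}\int_c\psi_{q,j}\,ds.\qed$$

The next lemma is the count on which the argument rests.

\begin{lem}\label{count} Each $k$-tuple is related to at most $\tau^{o(1)}$ tuples. \end{lem}

\pf It is enough to show that at most $\tau^{o(1)}$ classes $c'$ have their $g_*$-geodesic within $10\delta$ of $|\bc|$. We work in $\tilde M$ with the metric $g_*$, and tile it by the translates of a bounded fundamental domain.

Cut $|\bc|$ into $N\leq C\log\tau$ geodesic arcs of length at most 1. A set of bounded diameter meets at most $CN$ lifts of these arcs. Let $\tilde c$ be a unit speed lift of $c'$ starting in the fundamental domain. Let $l_0\leq1$ be a positive lower bound for the lengths of all classes.

Any point $\tilde c(u)$ lies on a subarc of $\tilde c$ of length $l_0$, and this subarc is covered by the $C\delta$-neighbourhoods of at most $CN$ lifted arcs. So one lifted arc $\alpha$ is within $C\delta$ of two points of the subarc which are at least $l_0/CN$ apart. Extend $\alpha$ to a complete geodesic. For one of its two orientations, it has a tangent vector within $CN\delta\leq\delta^{1/2}$ of $\tilde c\,'(u)$. The geodesic flow expands distances at a bounded exponential rate. Hence $\tilde c$ follows this geodesic within distance 1 for a further time $\Lambda=C^{-1}\log(1/\delta)$.

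Given the tile containing $\tilde c(u)$, there are at most $CN$ choices of $\alpha$ and its orientation. So there are at most $CN$ possible tiles for $\tilde c(u+\Lambda)$. For a final step of unknown length less than $\Lambda$ there are at most $CN\Lambda$ possible tiles.

The last tile determines the deck transformation joining the ends of $\tilde c$, and therefore the class. Since $\Lambda\asymp\sqrt{\log\tau}$, the number of classes is at most
$$C\Lambda\,(CN)^{1+C\log\tau/\Lambda}=\exp\big(O(\sqrt{\log\tau}\,\log\log\tau)\big).\qed$$

Unrelated tuples will be removed by integration by parts. Let $\Phi$ be real, and suppose that for some $j$ and all $m$ we have on the cube
$$|\partial_j\Phi|\geq\tau^{0.56},\qquad|\partial_j^m\Phi|\leq C_m\tau\log\tau,\qquad|\partial_j^mf|\leq C_m(\log\tau)^mf_* .$$
Then for every $B$
\begin{equation}\label{parts}|\Ee_q\,fe^{-i\Phi}|\leq C_B\,f_*\,\tau^{-B}.\end{equation}
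Indeed, the density of $\omega_j$ is smooth and compactly supported, so there are no boundary terms. Each integration by parts in $\omega_j$ gains at least a factor $\tau^{1-2(0.56)}\log\tau\leq\tau^{-0.1}$.

\section{Square-root cancellation for lengths of order $\log|t|$}

\subsection{Moments}

\begin{prop}\label{moment} Let $A,B,\epsilon>0$. Let $\alpha_c$ be nonrandom complex numbers, supported on classes of $g_0$-length at most $A\log\tau$. Let $0\leq\sigma\leq A$ and $\tau\leq t\leq2\tau$. If $\tau\geq\tau_0(A,B,\epsilon)$, then with probability at least $1-\tau^{-B}$
$$\Big|\sum_c\alpha_ce^{-s\ell_c}\Big|\leq\tau^\epsilon\Big(\sum_c|\alpha_c|^2e^{-2\sigma\ell_c}\Big)^{1/2}.$$
\end{prop}

\pf Denote the sum on the left by $S$, and freeze the levels other than $q$. Put $f_c=|\alpha_c|e^{-\sigma\ell_c^*}$ and $V=\sum f_c^2$. For a $k$-tuple $\bc$, let $f_\bc$ be the product of the $f_c$, and let $\ell_\bc$ be the sum of the $\ell_c$. Expanding $|S|^{2k}$ gives a sum over pairs $(\bc,\bc')$ with phases $\Phi=t(\ell_\bc-\ell_{\bc'})$.

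If $\bc\not\sim\bc'$, Lemma \ref{separate} gives $|\partial_j\Phi|\geq\tau^{2/3}$ for some $j$. By (\ref{derivs}) and (\ref{parts}), the expectation of the term is $O(\tau^{-B'}f_\bc f_{\bc'})$ for every $B'$. By Cauchy--Schwarz, $(\sum f_c)^{2k}\leq\tau^{Ck}V^k$. So these terms contribute $O(V^k)$ once $B'$ is large.

By Lemma \ref{count}, the related pairs contribute at most
$$C\sum_{\bc\sim\bc'}f_\bc f_{\bc'}\leq C\sum_{\bc\sim\bc'}f_\bc^2\leq\tau^{o(1)}V^k .$$
Thus $\Ee_q|S|^{2k}\leq\tau^{o(1)}V^k$. By (\ref{derivs}), $V\asymp\sum|\alpha_c|^2e^{-2\sigma\ell_c}$ on the cube. Markov's inequality with $2k\epsilon>B+1$ gives the result, uniformly in the frozen variables. \qed

\subsection{Almost sure bounds}

\begin{cor}\label{as} Almost surely, for all $A,\epsilon>0$ there is $t_0$ with the following property. Let $|t|\geq t_0$ and $0\leq\sigma\leq A$. Let $p,p'$ be words with $p'$ nonempty, and suppose $n,|p|,|p'|\leq A\log|t|$. Then
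\begin{equation}\label{H1}\Big|\sum_{|v|=n}e^{-s\ell(pvp')}\Big|\leq|t|^\epsilon\Big(\sum_{|v|=n}e^{-2\sigma\ell(pvp')}\Big)^{1/2},\end{equation}
where $v$ runs over the words for which $pvp'$ is admissible, and
\begin{equation}\label{H2}|Z_n(s)|\leq|t|^\epsilon\Big(\sum_{|w|=n,\ w\ {\rm cyclic}}e^{-2\sigma\ell_{c(w)}}\Big)^{1/2}.\end{equation}
\end{cor}

\pf We may take $A$ and $\epsilon$ rational, and $t\in[\tau,2\tau]$ with $\tau$ a power of 2. Negative $t$ follow by conjugation. The elements $\gamma_{pvp'}$ in (\ref{H1}) are distinct, and the multiplicities in $Z_n$ are $O(\log\tau)$. So Proposition \ref{moment} applies to both sums, with a larger $A$ and with $\epsilon/2$ in place of $\epsilon$.

There are at most $\tau^C$ choices of $(n,p,p')$, and each sum has at most $\tau^C$ terms. By Cauchy--Schwarz, the $s$-derivative of each sum is at most $\tau^C$ times the square root on the right. It is therefore enough to test $s$ on a grid of mesh $\tau^{-C-1}$. This makes a polynomial number of tests in $\tau$. Take $B$ large and apply the Borel--Cantelli lemma. \qed

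\section{The zero-free region: Proof of Theorem A}

Fix a metric satisfying Corollary \ref{as}; the rest of the proof is deterministic. Fix $\sigma_0>h/2$, take $\beta$ from (\ref{beta}), and let $\sigma_0\leq\sigma\leq h+2$. We may assume that $t$ is large and positive. Constants do not depend on $s$. By Lemma \ref{jacobi}(ii) and Cauchy--Schwarz,
\begin{equation}\label{bn}b_n:=\sum_{|w|=n}D(w)e^{-\sigma\ell(w)}\leq Ce^{-2\beta n}.\end{equation}

\subsection{The transfer operator}

For functions on infinite words define
$$|u|_D=\sup_{|p|\geq1}\ \sup_{x,y\in[p]}\frac{|u(x)-u(y)|}{D(p)},\qquad\|u\|=\|u\|_\infty+|u|_D ,$$
and let
$${\cal L}u(x)=\sum_{a}e^{-sr(ax)}u(ax),$$
where $a$ runs over the letters that can precede $x$.

For each nonempty word $p$ choose $x_p\in[p]$, taking $x_p=ppp\dots$ if $p$ is cyclic. Let $p^-$ be $p$ without its last letter. Lemma \ref{jacobi}(i) gives $D(p^-)\asymp D(p)$.

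\begin{prop}\label{norm} For large $t$ and all $n\geq0$ we have $\|{\cal L}^n\|\leq Ct^2e^{-\beta n/2}$. \end{prop}

\pf Put $n_0=\lceil6\beta^{-1}\log t\rceil$. In the first three steps $1\leq n\leq n_0$.

{\it Step 1: cylinders.} For $|p|=j\leq n$ we have
$${\cal L}^n1_{[p]}(x)=\sum_{|v|=n-j}e^{-sr_n(pvx)} .$$
Let $p'$ consist of the first $N$ letters of $x$. By (\ref{roof}), replacing $r_n(pvx)$ by $\ell(pvp')-\ell(p')$ changes each term by $O(t\theta^Ne^{-\sigma\ell(p)})$. There are at most $e^{Cn_0}$ terms. If $N$ is a large enough multiple of $\log t$, the total change is at most $e^{-\sigma\ell(p)-2\beta n_0}$. We bound the new sum by (\ref{H1}) with $\epsilon=1$, and then use (\ref{add}) and (\ref{beta}). The result is
\begin{equation}\label{cyl}\|{\cal L}^n1_{[p]}\|_\infty\leq Ct\,e^{-\sigma\ell(p)}e^{-2\beta(n-j)} .\end{equation}

{\it Step 2: the supremum norm.} Put $u_p=u(x_p)$ if $|p|=1$, and $u_p=u(x_p)-u(x_{p^-})$ otherwise. Then
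$$u=\sum_{1\leq|p|\leq n}u_p1_{[p]}+R,\qquad|u_p|\leq CD(p)\|u\| ,$$
and $|R|\leq D(p)\|u\|$ on each cylinder $[p]$ with $|p|=n$. By (\ref{cyl}) and (\ref{bn}),
\begin{equation}\label{sup}\|{\cal L}^nu\|_\infty\leq C\Big(t\sum_{j=1}^nb_je^{-2\beta(n-j)}+b_n\Big)\|u\|\leq Ct\,e^{-\beta n}\|u\| .\end{equation}
The final bound is trivially true for $n=0$ as well.

{\it Step 3: the seminorm.} Let $x,y\in[p]$ with $|p|\geq1$. The same words can precede $x$ and $y$. Put
$$F_j=\sum_{|w|=j}e^{-sr_j(wy)}({\cal L}^{n-j}u)(wx),\qquad0\leq j\leq n,$$
so that $F_0={\cal L}^nu(x)$. Writing $w=aw'$ with $a$ a letter, we have
$$F_{j-1}-F_j=\sum_{|w|=j}e^{-sr_{j-1}(w'y)}\big(e^{-sr(wx)}-e^{-sr(wy)}\big)({\cal L}^{n-j}u)(wx).$$
The difference in parentheses is $O(tD(wp))=O(tD(w)D(p))$. Hence
$$|F_{j-1}-F_j|\leq Ct\,D(p)\,b_j\,\|{\cal L}^{n-j}u\|_\infty .$$
Similarly $|F_n-{\cal L}^nu(y)|\leq CD(p)\,b_n|u|_D$. Summing over $j$, and using (\ref{bn}) and (\ref{sup}), we get $|{\cal L}^nu|_D\leq Ct^2e^{-\beta n}\|u\|$.

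{\it Step 4: iteration.} We have shown that $\|{\cal L}^n\|\leq Ct^2e^{-\beta n}$ for $n\leq n_0$. Since $e^{-\beta n_0/2}\leq t^{-3}$, it follows that $\|{\cal L}^{n_0}\|\leq e^{-\beta n_0/2}$ for large $t$. Write a general $n$ as a multiple of $n_0$ plus a remainder. \qed

\subsection{Periodic orbits}

\begin{lem}\label{ruelle} For large $t$ and all $n\geq1$ we have $|Z_n(s)|\leq Ct^3e^{-\beta n/2}$. \end{lem}

\pf Let $|p|=n$. Then ${\cal L}^n1_{[p]}(x_p)$ equals $e^{-s\ell_{c(p)}}$ if $p$ is cyclic, and vanishes otherwise. The indicator of a cylinder is the sum of the indicators of its one-letter extensions. Telescoping therefore gives
$$Z_n(s)=\sum_{|p|=1}{\cal L}^n1_{[p]}(x_p)+\sum_{2\leq|p|\leq n}\big({\cal L}^n1_{[p]}(x_p)-{\cal L}^n1_{[p]}(x_{p^-})\big).$$
The term indexed by $p$ is at most $CD(p)\|{\cal L}^n1_{[p]}\|$.

If $|p|=j$, the function ${\cal L}^j1_{[p]}$ equals $e^{-sr_j(px)}$ when $px$ is admissible, and is zero otherwise. By (\ref{roof}) its norm is at most $Ct\,e^{-\sigma\ell(p)}$. Thus
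$$|Z_n(s)|\leq Ct\sum_{j=1}^nb_j\|{\cal L}^{n-j}\| ,$$
and we conclude by (\ref{bn}) and Proposition \ref{norm}. \qed

We can now finish the proof of Theorem A. Let $\epsilon>0$ and $\sigma_0=h/2+\epsilon/2$. For $n\leq8\beta^{-1}\log t$, the bounds (\ref{H2}) and (\ref{beta}), with $\ell_{c(w)}=\ell(w)+O(1)$, give $|Z_n(s)|\leq Ct^\epsilon e^{-2\beta n}$. By Lemma \ref{ruelle}, the remaining terms have sum $O(1)$.

So the series in (\ref{euler}) converges locally uniformly for $\sigma_0\leq\sigma\leq h+2$ and $|t|\geq t_0$, and its sum is $O(|t|^\epsilon)$. It continues $\log\zeta$ holomorphically to the interior of this region. For $\sigma\geq h+1$ the Euler product shows that $\log\zeta$ is bounded. All zeros and poles with $\sigma\geq h/2+\epsilon$ therefore lie in a compact set. As $\zeta$ is meromorphic, they are finite in number. \qed

\section{The prime geodesic theorem: Proof of Theorem B (a)}

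Let $\Psi(T)=\sum\ell_c$, summed over $c\in{\cal P}$ and $m\geq1$ with $m\ell_c\leq T$. For $\sigma>h$ we have $-\zeta'/\zeta(s)=\int e^{-sT}d\Psi(T)$.

Put $\epsilon'=\epsilon/(2+2h)$. Choose $\sigma_1\in(h/2,h/2+\epsilon')$ so that the line $\sigma=\sigma_1$ contains no zero or pole. Theorem A and Cauchy's estimate give $\zeta'/\zeta=O(|t|^{\epsilon'})$ for $\sigma\geq\sigma_1$ and large $|t|$.

Take $\varphi\in C_0^\infty(-1,1)$ with $\varphi\geq0$ and $\int\varphi=1$, and let $\check\varphi(z)=\int\varphi(y)e^{-zy}dy$. For $0<\eta<1$,
$$\Psi_\eta(T):=\int\Psi(T-\eta y)\varphi(y)\,dy=\frac1{2\pi i}\int_{\sigma=h+1}-\frac{\zeta'}\zeta(s)\,\check\varphi(\eta s)\,e^{sT}\frac{ds}s .$$
The function $\check\varphi$ decays rapidly in vertical strips, so we may move the contour to $\sigma=\sigma_1$. The new integral is $O(\eta^{-\epsilon'}e^{\sigma_1T})$, and at each pole crossed we have $\check\varphi(\eta s_j)=1+O(\eta)$.

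By monotonicity, $\Psi_\eta(T-\eta)\leq\Psi(T)\leq\Psi_\eta(T+\eta)$. Taking $\eta=e^{-hT/2}$ gives
$$\Psi(T)=\frac{e^{hT}}h+\sum_{\sigma_1<\Real s_j<h}\nu_j\frac{e^{s_jT}}{s_j}+O(e^{(h/2+\epsilon/2)T}).$$
The terms of $\Psi$ with $m\geq2$ contribute $O(Te^{hT/2})$. Partial summation now gives the theorem, since the $s_j$ with real part less than $h/2+\epsilon$ can be absorbed in the error. \qed

\section{Sharpness of the exponent: Proof of Theorem B (b)}

\subsection{A lower bound in mean square}

Fix a rational $\eta>0$, and $\chi\in C_0^\infty(-1,1)$ with $\chi\geq0$ and $\chi=1$ on $[-\frac12,\frac12]$. For a large integer $T$ put
$$\tau=e^{\eta T},\qquad\chi_c=\chi(\ell_c-T),\qquad S(t)=\sum_{c\in{\cal P}}\chi_ce^{-it\ell_c} .$$
Let $d\mu=2\tau^{-1}(1-t/\tau)\,dt$ on $[0,\tau]$, and let $I=[\tau^{0.9},\tau]$. Then $\mu$ is a probability measure, and $\int\cos(tx)\,d\mu(t)\geq0$ for all real $x$.

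\begin{prop}\label{lower} Almost surely, $\int_I|S|^2d\mu\geq\frac12\sum\chi_c^2$ for all large $T$. \end{prop}

\pf Freeze the levels other than $q$, as in \S2.2. Only the classes $c\in{\cal P}$ with $\ell_c^*\leq T+2$ can contribute. Let $N$ be their number, so that $N\leq\pi(T+3)$. Write $\int_I|S|^2d\mu=X+X'$, where $X$ collects the pairs $c\sim c'$ and $X'$ the pairs $c\not\sim c'$.

By Lemma \ref{count} there are at most $N\tau^{o(1)}$ related pairs. In each of their terms, extending the integral to $[0,\tau]$ costs $O(\tau^{-0.1})$ and makes the real part nonnegative. Hence
\begin{equation}\label{X}X\geq\sum\chi_c^2-N\tau^{-0.1+o(1)} .\end{equation}

The expansion of $\Ee_q|X'|^2$ runs over $c_1\not\sim c_2$ and $c_3\not\sim c_4$, and over $t,t'\in I$. The phases are
$$\Phi=t(\ell_{c_1}-\ell_{c_2})-t'(\ell_{c_3}-\ell_{c_4}).$$
If $(c_1,c_4)\not\sim(c_2,c_3)$, Lemma \ref{separate} gives $j$ with $|\partial_j\Phi|\geq\tau^{0.9-1/3}\geq\tau^{0.56}$. So (\ref{parts}) applies.

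By Lemma \ref{count} there are at most $N^2\tau^{o(1)}$ other quadruples. For each of them, apply Lemma \ref{separate} to $c_1\not\sim c_2$. This gives $j$ with $|\partial_j(\ell_{c_1}-\ell_{c_2})|\geq\tau^{-1/3}$. For fixed $t'$ we then have $|\partial_j\Phi(0)|\geq2\tau^{0.56}$, except for $t$ in an interval of length $4\tau^{0.56+1/3}\leq\tau^{0.9}$. By (\ref{derivs}), $\partial_j\Phi$ varies by at most $\tau^{1/2+o(1)}$ over the cube. So (\ref{parts}) applies outside that interval, which has $\mu$-measure at most $2\tau^{-0.1}$.

Since $N\leq\tau^C$, these estimates give $\Ee_q|X'|^2\leq N^2\tau^{-0.1+o(1)}$. Thus $|X'|\leq N\tau^{-0.01}$ outside an event of probability at most $\tau^{-0.07}$, which is summable in $T$. By Margulis's theorem,
$$\sum\chi_c^2\geq\pi(T+\tfrac12)-\pi(T-\tfrac12)\geq C^{-1}\pi(T+3)\geq C^{-1}N$$
for large $T$. The proposition follows from (\ref{X}) and the Borel--Cantelli lemma. \qed

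\subsection{Conclusion}

Fix a metric for which Proposition \ref{lower} holds for all rational $\eta>0$. For each $\eta$ and each large $T$ there is then $t\in I$ with $|S(t)|\geq e^{(h/2-\eta)T}$.

Suppose that $\pi(T)$ is a finite combination of functions $\Li_s(T)$ plus $O(e^{\sigma T})$. Insert this in
$$S(t)=\int\chi(y-T)e^{-ity}\,d\pi(y).$$
By repeated integration by parts, the smooth terms contribute $O(e^{CT}t^{-B})$ for every $B$, with $C$ independent of $B$. This is $O(1)$ for $t\in I$ once $B$ is large. By one integration by parts, the error contributes $O(\tau e^{\sigma T})$. Hence $h/2-\eta\leq\max(0,\sigma+\eta)$ for every rational $\eta>0$, and so $\sigma\geq h/2$. \qed

\noindent{\bf Proof of the Corollary}: The three theorems were deduced from the conclusions of Corollary \ref{as} and Proposition \ref{lower}. These are Borel conditions on a negatively curved metric, because lengths depend continuously on the metric and the parameters can be restricted to countable sets. Let ${\cal E}$ be the set of $u$ for which $e^{2u}g_0$ is negatively curved and fails one of them.

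Taking $g=e^{2u}g_0$, we have shown that for every $u\in C^\infty(M)$ the event $u+W\in{\cal E}$ has probability zero. The law of $W$ has compact support, so ${\cal E}$ is shy. A shy set has empty interior, and every conformal class contains a hyperbolic metric $g_0$. \qed

\end{document}
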